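\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Remarks on the minimal volume of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In this paper, we show that Gromov's minimal volume of a closed locally symmetric space of noncompact type need not be realized by the symmetric metric. In dimension greater than two, this metric is not even a local minimizer as soon as the universal cover has a hyperbolic plane as a factor, whether the lattice is reducible or not. For products of surfaces it misses the minimal volume by a factor exponential in the dimension. We also obtain counterexamples that are products of real, or of complex, hyperbolic manifolds of any given higher dimension.
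\end{abstract}
\maketitle

\section{Introduction}

In \cite{Gromov1982}, Gromov attached to each closed manifold $M$ the invariant
\[
\MinVol(M)=\inf\big\{\Vol(M,g):\ |K_g|\le 1\big\},
\]
where $K_g$ is the sectional curvature. The Gauss--Bonnet theorem gives $\MinVol(\Sigma)=2\pi|\chi(\Sigma)|$ for a surface $\Sigma$, and Gromov conjectured that hyperbolic metrics are optimal in every dimension. This was confirmed by Besson, Courtois and Gallot \cite{BCG1995} (see Boland--Connell--Souto \cite{BCS2005} for manifolds of finite volume).

\begin{theorem}[\cite{BCG1995}]\label{BCG}
If $(M,g_0)$ is a closed manifold of constant curvature $-1$, then $\MinVol(M)=\Vol(M,g_0)$.
\end{theorem}

Much less is known for the other closed locally symmetric spaces $(M,g_0)$ of noncompact type. We call $g_0$ \emph{normalized} if the minimum of the sectional curvature equals $-1$ on each irreducible factor of the universal cover. This is the smallest scaling of the factors for which $|K|\le1$. The basic question is whether
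\begin{equation}\label{question}
\MinVol(M)=\Vol(M,g_0)
\end{equation}
holds for every normalized $(M,g_0)$. We refer to Connell--Farb \cite{CFsurvey} for a survey of this circle of problems.

Several results point towards \eqref{question}. Its left hand side is positive, by the work of Connell--Farb \cite{CFdegree}, Lafont--Schmidt \cite{LS2006} and Bucher-Karlsson \cite{Bucher2007}. Symmetric metrics minimize the normalized volume entropy on quotients of products of rank one spaces of dimension at least three \cite{CFentropy}, and of products of hyperbolic planes \cite{Merlin2016}. LeBrun proved that the standard metric on a product of two hyperbolic surfaces minimizes the volume under its own scalar curvature lower bound \cite{LeBrun1996}, and that complex hyperbolic surfaces minimize it under a lower bound for a combination of sectional and scalar curvature \cite{LeBrun2001}. Moreover, by the splitting theorem \cite{GW1971,LY1972} and the Gauss--Bonnet theorem, no nonpositively curved metric on a product of two hyperbolic surfaces can violate \eqref{question}.

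In this paper, we show that \eqref{question} is false. The reason is that the curvature of a product reaches $-1$ only on planes tangent to the factors. Let the conformal structure of a surface factor vary with the remaining variables, in the direction of a holomorphic quadratic differential. To first order the copies of that factor become minimal surfaces. By the Gauss equation, the ambient curvature of their tangent planes then exceeds their intrinsic curvature, and by the Codazzi equation nothing is lost on nearby planes. This leaves room to shrink the factor, and leads to

\begin{theorem}\label{main}
Let $(M,g_0)$ be a normalized closed locally symmetric space of noncompact type with $\dim M>2$, whose universal cover has the hyperbolic plane $\HH^2$ as a factor. Then there are smooth metrics $g_\eps$, converging to $g_0$ in $C^\infty$ as $\eps\to0$, such that
\[
|K_{g_\eps}|\le1\quad\text{and}\quad \Vol(M,g_\eps)<\Vol(M,g_0).
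\]
In particular, $\MinVol(M)<\Vol(M,g_0)$.
\end{theorem}

Theorem \ref{main} applies to all closed quotients of $\HH^2\times\HH^2$, including the irreducible ones. For products the gain is uniform, and the second factor may be any manifold. (All manifolds are assumed connected.)

\begin{theorem}\label{gap}
For each $n\ge1$ there is $c_n>0$ such that
\[
\MinVol(\Sigma\times N)\le(1-c_n)\MinVol(\Sigma)\MinVol(N)
\]
for every closed orientable surface $\Sigma$ of genus at least two and every closed $n$-manifold $N$. In particular, for closed orientable hyperbolic surfaces $\Sigma_1,\dots,\Sigma_k$,
\[
\MinVol(\Sigma_1\times\cdots\times\Sigma_k)\le(1-c_2)^{\lfloor k/2\rfloor}\prod_{i=1}^k\Vol(\Sigma_i).
\]
\end{theorem}

One might expect \eqref{question} to be restored by excluding the factor $\HH^2$, as in Mostow's rigidity theorem. This is not the case.

\begin{theorem}\label{higher}
Let $(N,g_N)$ be a closed Riemannian manifold with $|K|\le 1$. The inequality
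\begin{equation}\label{strict}
\MinVol(M_1\times N)<\Vol(M_1,g_1)\Vol(N,g_N)
\end{equation}
holds in each of the following cases.
\begin{itemize}
\item[(i)] $(M_1,g_1)$ is a normalized closed complex hyperbolic manifold of complex dimension $m$, which carries $m$ holomorphic $1$-forms that are independent at some point, and $\dim N\ge m$. Such $M_1$ exist for every $m$.
\item[(ii)] $(M_1,g_1)$ is a suitable closed real hyperbolic manifold of any prescribed dimension $a\ge3$, and $\dim N\ge n_0$. Here $M_1$ and $n_0$ depend only on $a$.
\end{itemize}
\end{theorem}

By Theorem \ref{BCG}, the hyperbolic manifolds in (ii) satisfy $\MinVol(M_1^j)<\MinVol(M_1)^j$ for all large $j$. The metrics used for (ii) oscillate rapidly along $N$ and are not $C^2$-close to the product metric. All our examples are locally products. We do not decide \eqref{question} when the universal cover is irreducible, for instance for a single complex hyperbolic manifold.

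Second order deformations of product metrics were studied by Bourguignon--Deschamps--Sentenac \cite{BDS1972} in connection with Hopf's conjecture. The part of our calculation that takes place inside a surface factor is the familiar second variation of hyperbolic metrics, cf.\ Wolf \cite{Wolf1989}.

\section{Curvature of a perturbed product metric}

Let $(M,g_0)$ be a closed manifold with $|K_{g_0}|\le1$, whose universal cover is a Riemannian product of $k$ factors. Denote the metrics of the factors by $g_i$, and their parallel tangent distributions by $E_i$. Covariant derivatives, norms, traces and determinants refer to $g_0$ unless we indicate otherwise. We consider metrics
\[
g=g_0+u,\qquad u=\sum_{i=1}^ku_i,\qquad |u|\le\frac12,
\]
where $u_i$ is a symmetric form on $E_i$ that may depend on all the variables. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, define two symmetric bilinear forms on bivectors by
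\[
T^\pm(X\wedge Y,Z\wedge W)=g(X,Z)g(Y,W)-g(X,W)g(Y,Z)\pm g(R_g(X,Y)W,Z).
\]
For a plane $P$ with $g_0$-orthonormal basis $X,Y$, write $T^\pm(P)=T^\pm(X\wedge Y,X\wedge Y)$, so that $T^\pm(P)=(1\pm K_g(P))|X\wedge Y|_g^2$. In each proof we construct, for small $\eps>0$, a metric $g$ with
\begin{equation}\label{goal}
T^\pm(P)\ge-C\eps^3\ \text{ for all planes }P,\qquad \Vol(M,g)\le(1-c\eps^2)\Vol(M,g_0),
\end{equation}
where $c,C>0$ are independent of $\eps$. This suffices. Indeed, for a suitable $C'$ the metric $g_\eps=(1+C'\eps^3)g$ has $|K|\le1$, and its volume is at most $(1-\frac c2\eps^2)\Vol(M,g_0)$ for small $\eps$.

\subsection{Planes tangent to a factor}
Set
\[
A(X,Y,Z)=\frac12\big(\nabla_Xu(Y,Z)+\nabla_Yu(X,Z)-\nabla_Zu(X,Y)\big)=g(\nabla^g_XY-\nabla_XY,Z).
\]
The standard formula comparing the curvatures of two connections reads
\begin{align}\label{curv}
g(R_g(X,Y)Z,W)&=g(R_{g_0}(X,Y)Z,W)+\nabla_XA(Y,Z,W)-\nabla_YA(X,Z,W)\nonumber\\
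&\quad+\langle A(X,Z,\cdot),A(Y,W,\cdot)\rangle_g-\langle A(Y,Z,\cdot),A(X,W,\cdot)\rangle_g .
\end{align}
Hence, for an orthonormal frame $\{e_\alpha\}$,
\begin{equation}\label{plane}
T^+(P)=1+K_{g_0}(P)+L_Pu+\det(u|_P)-\sum_\alpha\det\big(A(\cdot,\cdot,e_\alpha)|_P\big)+O(|u||\nabla u|^2),
\end{equation}
where the linear term is
\[
L_Pu=\tr_Pu+u(R_{g_0}(X,Y)Y,X)+\nabla_XA(Y,Y,X)-\nabla_YA(X,Y,X).
\]

Recall that a symmetric $2$-tensor is \emph{Codazzi} if its covariant derivative is totally symmetric. Suppose that $P$ is tangent to a totally geodesic surface $S$ of curvature $-1$. Then $L_Pu$ depends only on the restriction $u|_S$, and
\begin{equation}\label{linear}
L_Pu=\begin{cases}\frac12\tr_Pu&\text{if $u|_S$ is Codazzi},\\[2pt]
\phi-\frac12\Delta_S\phi&\text{if $u|_S=\phi\, g_0|_S$}.\end{cases}
\end{equation}
In the first case $A=\frac12\nabla u$ on $S$, and by the Ricci identity the last two terms of $L_Pu$ add up to $\frac12(u(X,X)-u(Y,Y))$. In the second case $A(Y,Y,X)=-\frac12X\phi$ and $A(X,Y,X)=\frac12Y\phi$.

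Now let $X,Y,Z\in E_i$ and $\nu,\nu'\perp E_i$. All covariant derivatives of $u$ are block diagonal, so
\begin{equation}\label{normal}
A(X,Y,\nu)=-\frac12\nabla_\nu u(X,Y),\qquad A(X,\nu,\nu')=\frac12\nabla_Xu(\nu,\nu').
\end{equation}
Put $d_iu(X,Y,Z)=\nabla_Xu(Y,Z)-\nabla_Yu(X,Z)$. Since $R_{g_0}(X,\nu)=0$ and $R_{g_0}(X,Y)\nu=0$, we obtain from \eqref{curv} and \eqref{normal} that
\begin{equation}\label{cross}
\begin{split}
g(R_g(X,Y)Z,\nu)&=-\frac12\nabla_\nu(d_iu)(X,Y,Z)+O(|\nabla u|^2),\\
g(R_g(X,Y)\nu,\nu')&=O(|\nabla u|^2).
\end{split}
\end{equation}
The splitting is also $g$-orthogonal. Thus \eqref{cross} gives, up to sign, all the entries of $T^\pm$ between $\Lambda^2E_i$ and its orthogonal complement. Finally, if $u_i\equiv0$ then $A(X,Y,\cdot)\equiv0$ for $X,Y\in E_i$, and therefore
\begin{equation}\label{untouched}
T^\pm(P)=1\pm K_{g_0}(P)\ge0\qquad\text{for }P\subset E_i.
\end{equation}

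\subsection{General planes}
Let $V=E_1\oplus\cdots\oplus E_k$ be an orthogonal sum of Euclidean spaces. We call a bivector \emph{mixed} if it is orthogonal to every $\Lambda^2E_i$.

\begin{lemma}\label{tilt}
Let $T$ be a symmetric bilinear form on $\Lambda^2V$, let $\eta>0$, and let $0\le\gamma_i\le\eta$. Assume that
\begin{itemize}
\item[(i)] $T(\beta,\beta)\ge2\eta|\beta|^2$ for all mixed $\beta$;
\item[(ii)] $|T(\alpha,\beta)|\le\gamma_i|\alpha||\beta|$ whenever $\alpha\in\Lambda^2E_i$ and $\beta\perp\Lambda^2E_i$.
\end{itemize}
Let $\omega=X\wedge Y$, and let $\omega_i=X_i\wedge Y_i$ be its component in $\Lambda^2E_i$. Then
\[
T(\omega,\omega)\ge\sum_{i=1}^k\Big(T(\omega_i,\omega_i)-\frac{k\gamma_i^2}{\eta}|\omega_i|^2\Big).
\]
\end{lemma}

\begin{proof}
The mixed part of $\omega$ is $\omega'=\sum_{i<j}\omega_{ij}$, with $\omega_{ij}=X_i\wedge Y_j-Y_i\wedge X_j$. If $G_i$ is the Gram matrix of $X_i,Y_i$, then
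\[
|\omega_{ij}|^2=\tr\big(G_i\,\mathrm{adj}\,G_j\big)\ge2\sqrt{\det G_i\det G_j}=2|\omega_i||\omega_j|.
\]
It follows that $2\sum_{i<j}|T(\omega_i,\omega_j)|\le\eta|\omega'|^2$. We also have
\[
2|T(\omega_i,\omega')|\le\frac\eta k|\omega'|^2+\frac{k\gamma_i^2}\eta|\omega_i|^2 .
\]
Expanding $T(\omega,\omega)$ and using $T(\omega',\omega')\ge2\eta|\omega'|^2$ gives the result.
\end{proof}

\section{Hyperbolic plane factors}

Assume now that the first $l\ge 1$ factors are hyperbolic planes. Write $\Delta_i$ for the Laplacian of the $i$-th factor. We call a smooth tensor $h=\sum_{i\le l}h_i$ on $M$ \emph{admissible} if each $h_i$ is a symmetric form on $E_i$ that is traceless and Codazzi along every leaf of $E_i$. On a leaf, $h_i$ is then the real part of a holomorphic quadratic differential, and
\begin{equation}\label{simons}
\Delta_ih_i=-2h_i.
\end{equation}
Let $\phi_i$ be smooth functions such that $\sum_{i\le l}\phi_ig_i$ is defined on $M$ and
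\begin{equation}\label{phi}
\phi_i-\frac12\Delta_i\phi_i\ge\frac12|h_i|^2-\frac18|\nabla h_i|^2,\qquad i\le l.
\end{equation}
Here $\nabla h_i$ includes the derivatives in all directions. We claim that the metric
\begin{equation}\label{metric}
g=g_0+\eps h+\eps^2\sum_{i\le l}\phi_ig_i
\end{equation}
satisfies, for $0<\eps\le\eps_0$,
\begin{equation}\label{claim}
T^\pm(P)\ge-C\eps^3,\qquad
dv_g=\Big(1+\eps^2\sum_{i\le l}\big(\phi_i-\tfrac14|h_i|^2\big)+O(\eps^3)\Big)dv_{g_0},
\end{equation}
where $\eps_0$ and the constants depend only on $\dim M$ and on the $C^2$-norms of the $h_i$ and $\phi_i$.

The volume expansion holds because $h$ is traceless. To prove the curvature bound, first take $P=E_i$ with $i\le l$. By the Codazzi equation for $e_\alpha\in E_i$, and by \eqref{normal} for $e_\alpha\perp E_i$,
\[
A(\cdot,\cdot,e_\alpha)|_P=\pm\frac\eps2\nabla_{e_\alpha}h_i+O(\eps^2).
\]
A traceless symmetric $2\times2$ matrix $B$ has $\det B=-\frac12|B|^2$. Hence \eqref{plane}, \eqref{linear} and \eqref{phi} give
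\[
T^+(E_i)=\eps^2\Big(\phi_i-\frac12\Delta_i\phi_i-\frac12|h_i|^2+\frac18|\nabla h_i|^2\Big)+O(\eps^3)\ge-C\eps^3,
\]
while $T^-(E_i)=2+O(\eps)$. Planes in the other factors are covered by \eqref{untouched}. For mixed $\beta$ we have $T^\pm(\beta,\beta)=(1+O(\eps))|\beta|^2$. Since $d_ih=0$ for all $i$, \eqref{cross} shows that Lemma \ref{tilt} applies with $\eta=\frac14$ and $\gamma_i=O(\eps^2)$. This proves \eqref{claim}.

We use \eqref{claim} first on a global product, where $h$ can be written down directly, and then on a general locally symmetric space.

\subsection{$M$: product of a surface and a closed manifold}
Fix $0<r<\frac1{10}$, and let $N$ be a closed $n$-manifold with $|K|\le1$ and diameter at least $r$. We claim that there are smooth functions $f,\psi$ on $N$ with
\begin{equation}\label{fpsi}
\|f\|_{C^2}+\|\psi\|_{C^2}\le C,\qquad 0\le\psi\le|\nabla f|^2,\qquad\int_N\psi\ge c\Vol(N),
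\end{equation}
where $c,C>0$ depend only on $n$ and $r$.

We use a standard smoothing that needs no bound on the injectivity radius, cf.\ \cite{CG1991}. Fix a smooth $\chi\ge0$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$. For $\rho<\frac1{10}$ and a bounded Borel function $v$, let $S_\rho v(x)$ be the mean of $v\circ\exp_x$ on $T_xN$ with respect to $\chi(|\xi|/\rho)$ times the pulled back volume. It lies between the infimum and the supremum of $v$ on $B_\rho(x)$. For $x$ near $x_0$, it can be computed in the unit ball of $T_{x_0}N$ with the pulled back metric. This ball is strongly convex, and there $S_\rho v(x)$ is the mean of the lift of $v$ against $\chi(d(x,\cdot)/\rho)$. Thus $S_\rho v$ is smooth, and Hessian and volume comparison give $\|S_\rho v\|_{C^2}\le C(n,\rho)\sup|v|$.

Let $\{x_j\}$ be a maximal $r$-separated set, let $v$ be the distance to it, and put $f=S_{r/8}v$. Then $|f-v|\le r/8$. From each $x_j$ there starts a minimizing geodesic of length $r/2$, and $v=r/2$ at its end. So $|\nabla f(y_j)|\ge\frac12$ at some point $y_j$ of this geodesic. By the Hessian bound, $|\nabla f|\ge\frac14$ on $B_{3\rho}(y_j)$ for some $\rho=\rho(n,r)<\frac1{10}$. Take
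\[
\psi=\frac1{16}S_\rho\mathbf 1_{\bigcup_jB_{2\rho}(y_j)}.
\]
This function equals $\frac1{16}$ on $\bigcup_jB_\rho(y_j)$ and vanishes outside $\bigcup_jB_{3\rho}(y_j)$. The set $\{y_j\}$ is $2r$-dense, so the Bishop--Gromov inequality, applied to a maximal $2\rho$-separated subset of it, completes the proof of \eqref{fpsi}.

\bigskip
\noindent{\bf Proof of Theorem \ref{gap}}: Every $\Sigma$ covers the surface of genus two, so we may assume that $\Sigma$ has genus two. Fix a hyperbolic metric and a traceless Codazzi tensor $H\not\equiv0$ on $\Sigma$.

By the theorem of Gromov \cite{Gromov1978} and Ruh \cite{Ruh1982}, there is $r=r(n)\in(0,\frac1{10})$ such that a closed $n$-manifold with $|K|\le1$ and diameter less than $r$ is an infranilmanifold. If $N$ is an infranilmanifold, then both $N$ and $\Sigma\times N$ have minimal volume zero. Otherwise, \eqref{fpsi} is available for every metric $g_N$ with $|K|\le1$. Fix such a metric, and solve on $\Sigma$
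\[
\varphi_0-\frac12\Delta\varphi_0=\frac12|H|^2-\frac18|\nabla H|^2,\qquad
\varphi_1-\frac12\Delta\varphi_1=\frac18|H|^2 .
\]
By \eqref{simons}, $\int_\Sigma\varphi_0=\frac14\int_\Sigma|H|^2$. On $\Sigma\times N$, set $l=1$ and
\[
h=fH,\qquad\phi_1=f^2\varphi_0-\psi\varphi_1 .
\]
Since $|\nabla h|^2=f^2|\nabla H|^2+|\nabla f|^2|H|^2$ and $\psi\le|\nabla f|^2$, the inequality \eqref{phi} holds. Moreover,
\[
\int_{\Sigma\times N}\Big(\phi_1-\frac14|h|^2\Big)=-\frac18\int_\Sigma|H|^2\int_N\psi\le-c\Vol(\Sigma\times N).
\]
Thus \eqref{claim} yields \eqref{goal} with constants depending only on $n$. Choosing $\eps=\eps(n)$ small, we get
\[
\MinVol(\Sigma\times N)\le(1-c_n)\Vol(\Sigma)\Vol(N,g_N),
\]
and it remains to take the infimum over $g_N$. The second assertion follows by grouping the surfaces in pairs, since a product of metrics with $|K|\le1$ again has $|K|\le1$. \qed

\subsection{$M$: general locally symmetric space}
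Let $M=\Gamma\backslash\widetilde M$ be as in Theorem \ref{main}, and let the first $l$ factors be all the hyperbolic plane factors of $\widetilde M$. The group $\Gamma$ may permute them. Denote by $\nabla^\perp h_i$ the derivative of $h_i$ in the directions orthogonal to $E_i$. We claim that
\begin{equation}\label{exist}
\text{there is an admissible $h$ on $M$ with }\ \nabla^\perp h_1\not\equiv0 .
\end{equation}

Write $\widetilde M=\HH^2\times Y$, with $\dim Y>0$. Let $\Gamma'\subset\Gamma$ be the subgroup preserving this splitting, and let $\Gamma_1\subset\Gamma'$ be the kernel of the action on $Y$. A finite index subgroup of $\Gamma$ is a product of irreducible lattices \cite[Chapter V]{Raghunathan1972}, and $\Gamma$ is torsion free. Hence $\Gamma_1$ is either trivial or cocompact on $\HH^2$. In both cases $S=\Gamma_1\backslash\HH^2$ carries a traceless Codazzi tensor $H\not\equiv 0$ with $\int_S|H|<\infty$. Indeed, in the first case we take $H=\mathrm{Re}\,(dz^2)$ on the unit disk. In the second case such tensors form a space of dimension $-3\chi(S)>0$.

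For $f\in C_0^\infty(Y)$, form the Poincar\'e series
\[
h=\sum_{\sigma\in\Gamma_1\backslash\Gamma}\sigma^*(fH).
\]
Let $\Omega\subset Y$ be a bounded open set containing the $1$-neighborhood of the support of $f$. The Cauchy estimates give
\[
|\nabla^j(fH)|(p)\le C(j,f)\int_{B_1(p)}\mathbf 1_\Omega|H|,\qquad j\ge0.
\]
The unit balls centered on a $\Gamma$-orbit have uniformly bounded overlap, and $\mathbf 1_\Omega|H|$ is integrable on $S\times Y$. So the series converges locally uniformly with all derivatives, and $h$ is admissible. Its component $h_1$ is the sum over $\Gamma_1\backslash\Gamma'$.

Choose $z_0$ with $H(z_0)\ne0$, and choose $y_0\in Y$ that is fixed by no element of $\Gamma'\setminus\Gamma_1$. Let $f=f_r$ be supported in $B_r(y_0)$, with $|df_r|\le C$ and with $df_r(y_0)=\xi\neq0$ independent of $r$. Consider the series for $\nabla^\perp h_1(z_0,y_0)$. Each term other than the one of the identity vanishes for small $r$. By the estimate above, the series has a summable majorant independent of $r\le1$. Therefore $\nabla^\perp h_1(z_0,y_0)\to\xi\otimes H(z_0)\ne0$ as $r\to0$, which proves \eqref{exist}.

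\bigskip
\noindent{\bf Proof of Theorem \ref{main}}: Take $h$ as in \eqref{exist}. For $i\le l$, solve
\begin{equation}\label{leafwise}
\phi_i-\frac12\Delta_i\phi_i=\frac12|h_i|^2-\frac18|\nabla h_i|^2
\end{equation}
on $\widetilde M$, by integrating the right hand side in the $i$-th variable against the Green kernel of $1-\frac12\Delta$ on $\HH^2$. This kernel is integrable and invariant under isometries, so $\sum_i\phi_ig_i$ descends to $M$. The right hand side of \eqref{leafwise} has bounded derivatives of all orders. Thus derivatives in the other variables pass under the integral, and elliptic regularity in the $i$-th variable shows that $\phi_i$ is smooth.

Sum \eqref{leafwise} over $i$ and integrate over $M$. The term $\sum_i\Delta_i\phi_i$ is a divergence, and \eqref{simons} gives
\[
\int_M\sum_i|\nabla h_i|^2=\int_M\sum_i\big(2|h_i|^2+|\nabla^\perp h_i|^2\big).
\]
By \eqref{claim}, the metric \eqref{metric} therefore satisfies $T^\pm(P)\ge-C\eps^3$ and
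\[
\Vol(M,g)=\Vol(M,g_0)-\frac{\eps^2}8\int_M\sum_{i\le l}|\nabla^\perp h_i|^2+O(\eps^3).
\]
This is \eqref{goal}, and the rescaled metrics $g_\eps$ converge smoothly to $g_0$. \qed

\section{Factors of higher dimension}

In this section $M=M_1\times N$, $g_0=g_1+g_N$, $E_1=TM_1$ and $E_2=TN$. We write $(x,y)$ for points of $M$. We always take $u_2=0$, so that \eqref{untouched} applies to planes in $E_2$.

\subsection{$M_1$: complex hyperbolic manifold}
We first recall why the manifolds in Theorem \ref{higher}(i) exist; the argument is well known, cf.\ \cite{Clozel1992}. For every $m$ there is a closed arithmetic ball quotient with a nonzero holomorphic $1$-form $\theta$, see \cite{Kazhdan1977} and \cite[Chapter VIII]{BW2000}. At a point of the ball where $\theta\neq0$, its translates by the isotropy group span the cotangent space. The commensurator of an arithmetic lattice is dense \cite{Borel1966}, so $m$ translates of $\theta$ by the commensurator are independent there. They are all defined on a common finite cover.

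\bigskip
\noindent{\bf Proof of Theorem \ref{higher}(i)}: Let $\theta_1,\dots,\theta_m$ be the given forms. We take
\[
u=\eps h+\eps^2\phi\, g_1,\qquad h=\sum_{j=1}^mf_j(y)\,\mathrm{Re}\,(\theta_j^2),
\]
with $f=(f_1,\dots,f_m)$ and $\phi$ chosen below. The constants $c_0,C_0,C_1$ will not depend on $f$ or $\phi$, whereas $C$ may.

Every complex line $\ell\subset E_1$ is tangent to a totally geodesic holomorphic curve of curvature $-1$, on which $h$ restricts to a traceless Codazzi tensor. Hence $L_\ell h=0$, and $d_1h(X,Y,Z)=0$ for $X,Y,Z\in\ell$, identically in $y$. For a unit vector $e\in\ell$ and an orthonormal frame $\{\nu\}$ of $E_2$, put
\[
G_\ell=-\frac14\sum_\nu\det(\nabla_\nu h|_\ell)=\frac14\Big|\sum_j\theta_j(e)^2\,df_j\Big|^2\ge0 .
\]
Let $P\subset E_1$ be a plane, and let $s$ be the sine of its K\"ahler angle. Then $1+K_{g_0}(P)=\frac34s^2$, and $P$ lies at distance $O(s)$ from a complex line $\ell$. By \eqref{plane}--\eqref{normal},
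\begin{equation}\label{ball}
T^+(P)\ge\frac34s^2-C_0\eps|f|s+\eps^2\Big(\phi-\frac12\tr_\ell\nabla^2\phi+G_\ell-C_0|f|^2\Big)-C\eps^2s-C\eps^3,
\end{equation}
and $T^-(P)\ge1$ for small $\eps$.

Any tangent plane of $M$ is contained in $P\oplus E_2$ for some such $P$. By \eqref{cross}, Lemma \ref{tilt} applies to this subspace with $\eta=\frac14$, $\gamma_1=C(\eps s+\eps^2)$ and $\gamma_2=C\eps^2$. After subtracting $8\gamma_1^2$ from \eqref{ball} and minimizing in $s$, we find that the first part of \eqref{goal} holds provided that, for all $\ell$,
\begin{equation}\label{ballcond}
\phi-\frac12\tr_\ell\nabla^2\phi+G_\ell\ge C_1|f|^2,\qquad C_1=C_0+C_0^2 .
\end{equation}

Let $y_1,\dots,y_n$, $n\ge m$, be normal coordinates on $N$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_1\subset\R^n$ and supported in $B_2$. For small $r>0$ put $f_j=y_j\chi(y/r)$, so that $|f|\le2r$. There is an open set $\Omega\subset M_1$ on whose closure the $\theta_j$ are independent. On $\Omega\times B_r$ we then have $G_\ell\ge c_0>0$ for all $\ell$. Choose $0\le\varphi\in C_0^\infty(\Omega)$, not identically zero, with $\varphi+|\nabla^2\varphi|\le c_0$, and set
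\[
\phi=C_1|f|^2-\varphi(x)\chi(2y/r).
\]
Then \eqref{ballcond} holds. The first term of $\phi$ has integral $O(r^{n+2})$, while the integral of the second is comparable to $r^n$. So we may fix $r$ with $\int_M\phi<0$. Since $h$ is traceless,
\[
\Vol(M,g)=\Vol(M,g_0)+\eps^2\int_M\Big(m\phi-\frac14|h|^2\Big)+O(\eps^3),
\]
and \eqref{goal} follows. \qed

\subsection{$M_1$: real hyperbolic manifold}
Here all planes of $E_1$ have curvature $-1$, and the linear term in \eqref{plane} no longer vanishes. We pay for it by enlarging the fibers. Concentration of measure on $N$ will make the average cost smaller than the gain.

\medskip
\noindent{\it Step 1. Codazzi tensors.} We claim that there are a closed hyperbolic $a$-manifold $M_1$ and traceless Codazzi tensors $H_1,\dots,H_p$ on it such that
\begin{equation}\label{positive}
-\sum_{\beta=1}^p\det(H_\beta|_P)\ge16\qquad\text{for all tangent planes }P.
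\end{equation}

By Millson \cite{Millson1976}, there is a closed arithmetic hyperbolic manifold $\Gamma\backslash\HH^a$ containing a closed embedded totally geodesic hypersurface $S$. Such a manifold carries a traceless Codazzi tensor $H\not\equiv 0$, see \cite{Lafontaine1983,JM1987}. We recall a proof. Let $v>0$ solve $av-\Delta v=\delta_S$, and put $H=\nabla^2v-vg_1$ away from $S$. This tensor is traceless, and it is Codazzi because the curvature is $-1$. Near $S$, the function $\tilde v=v+\frac12\sinh d(\cdot,S)$ solves $\Delta\tilde v=a\tilde v$, and $H=\nabla^2\tilde v-\tilde vg_1$. So $H$ extends smoothly across $S$. If $H$ vanished identically, then $\Delta_Sv=(a-1)v>0$ on the closed manifold $S$, which is impossible.

Regard $D(P)=-\det(H|_P)$ as a $\Gamma$-invariant Lipschitz function on the bundle of tangent planes of $\HH^a$. Its mean over the planes at a point is $|H|^2/(a(a-1))$, so its total mean is positive. Consider the $\Gamma$-invariant functions that are finite convex combinations of translates $D\circ\sigma$, with $\sigma$ in the commensurator of $\Gamma$, and let $\mathcal C$ be their uniform closure. The set $\mathcal C$ is compact by the Arzel\`a--Ascoli theorem, and all its elements have the same mean as $D$. Choose $D_*\in\mathcal C$ whose minimum $\mu$ is as large as possible.

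Suppose that $D_*$ is not constant. Since the commensurator is dense, it contains finitely many elements $\sigma_i$ such that $\max_iD_*\circ\sigma_i>\mu$ on a compact fundamental set. Average the functions $D_*\circ\sigma$ over the finitely many cosets $\Gamma\sigma\subset\bigcup_i\Gamma\sigma_i\Gamma$. The result belongs to $\mathcal C$ and is everywhere greater than $\mu$, a contradiction. So $D_*$ is a positive constant, and some convex combination $\sum_\beta c_\beta D\circ\sigma_\beta$ has a positive minimum. The tensors $\sqrt{c_\beta}\,\sigma_\beta^*H$ are defined on a common finite cover $M_1$. Multiplying them by a large constant gives \eqref{positive}.

\medskip
\noindent{\it Step 2. A family of tensors on $M_1$.} For $\zeta\in\R^p$, define
\[
V(\zeta)=\sum_\beta\zeta_\beta H_\beta+\Phi(\zeta)g_1,\qquad
\Phi(\zeta)=2b\Lambda\Big(\sqrt{\Lambda^2+|\zeta|^2}-\Lambda\Big),
\]
where $\frac12<b<1$ and $\Lambda>0$. Note that $0\le\Phi\le|\zeta|^2$, that $0\le\nabla^2\Phi\le2b$, and that $\nabla\Phi$ is bounded. We claim that $b$ and $\Lambda$ can be fixed so that
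\begin{equation}\label{family}
\frac12\tr_PV-\frac14\sum_\beta\det(\partial_\beta V|_P)\ge3\qquad\text{for all $\zeta$ and $P$}.
\end{equation}

To see this, let $t=(\tr_PH_\beta)_\beta\in\R^p$, and let $\tau>0$ be an upper bound for $|t|$. With $\lambda=b\Lambda/\sqrt{\Lambda^2+|\zeta|^2}$, we have $\nabla\Phi=2\lambda\zeta$ and $\Phi\ge\lambda|\zeta|^2$. By \eqref{positive}, the left hand side of \eqref{family} is at least
\[
4+\frac12\zeta\cdot t+\Phi-\frac14\nabla\Phi\cdot t-\frac14|\nabla\Phi|^2
\ge4+(1-\lambda)\Big(\lambda|\zeta|^2-\frac\tau2|\zeta|\Big).
\]
Let $\Lambda\ge2\tau$. If $|\zeta|\ge2\tau$, then $\lambda|\zeta|\ge\tau/2$ and the last term is nonnegative. If $|\zeta|\le2\tau$, that term is at least $-(1-\lambda)\tau^2$. This is at least $-1$ when $b$ is close to $1$ and $\Lambda$ is large, which proves \eqref{family}. We put
\[
\eta=\frac{1-b}4,\qquad B=\frac14\sup_{\beta,\zeta,P}\big|\det(\partial_\beta V|_P)\big|<\infty .
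\]

\medskip
\noindent{\it Step 3. A periodic model.} Choose a smooth periodic function $w$ on $\R$, with mean zero and $|w'|\le1$, such that the mean of $1-(w')^2$ is at most $1/(4pB)$. For an integer $q$, define on $\R^{pq}$, with coordinates $y_{\beta j}$,
\[
F_\beta(y)=q^{-3/4}\sum_{j=1}^qw(q^{1/4}y_{\beta j}),\qquad E(y)=\sum_{\beta=1}^p\big(1-|\nabla F_\beta|^2\big).
\]
The gradients $\nabla F_\beta$ are mutually orthogonal, and $|\nabla F_\beta|^2=\frac1q\sum_jw'(q^{1/4}y_{\beta j})^2\le1$. So $F=(F_1,\dots,F_p)$ is $1$-Lipschitz. Denote means over a period by a bar, and operator norms by $\|\cdot\|$. Then, with constants independent of $q$,
\begin{equation}\label{conc}
\overline{|F|^2}=O(q^{-1/2}),\qquad B\overline E\le\frac14,\qquad
\|\nabla^2F_\beta\|+|\nabla E|+\|\nabla^2E\|=O(q^{-1/4}).
\end{equation}
The first estimate holds because the summands of $F_\beta$ are independent and have mean zero. Now set
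\[
U(x,y)=V(F(y))+(BE(y)-1)g_1=\sum_\beta F_\beta H_\beta+\phi\,g_1,\qquad\phi=\Phi(F)+BE-1 .
\]
For each $y$ this is a Codazzi tensor on $M_1$. We claim that for large $q$,
\begin{align}
&\overline\phi\le-\frac12,\label{U1}\\
&\frac12\tr_PU-\frac14\sum_\nu\det(\partial_\nu U|_P)\ge1,\label{U2}\\
&\frac12\Big|\sum_{i,j=1}^a\partial_{\nu_i}\partial_{\nu_j}U(e_i,e_j)\Big|\le(1-3\eta)\sum_{i=1}^a|\nu_i|^2.\label{U3}
\end{align}
In \eqref{U2}, $\nu$ runs through an orthonormal basis of $\R^{pq}$. In \eqref{U3}, $\{e_i\}$ is an orthonormal frame of $E_1$ and the $\nu_i\in\R^{pq}$ are arbitrary.

Inequality \eqref{U1} follows from \eqref{conc} and $\Phi\le|\zeta|^2$. Since the $\partial_\beta V$ are bounded, \eqref{conc} also gives
\begin{align*}
\frac14\sum_\nu\det(\partial_\nu U|_P)&=\frac14\sum_\beta|\nabla F_\beta|^2\det(\partial_\beta V|_P)+O(q^{-1/4})\\
&\le\frac14\sum_\beta\det(\partial_\beta V|_P)+BE+O(q^{-1/4}).
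\end{align*}
By \eqref{family}, the left hand side of \eqref{U2} is thus at least $2-O(q^{-1/4})$. Finally,
\[
\partial_\nu\partial_{\nu'}U=\nabla^2\Phi\big(dF(\nu),dF(\nu')\big)g_1+O(q^{-1/4})|\nu||\nu'| ,
\]
and \eqref{U3} follows from $0\le\nabla^2\Phi\le2b=2(1-4\eta)$. We fix such a $q$ and put $n_0=pq$.

\bigskip
\noindent{\bf Proof of Theorem \ref{higher}(ii)}: Let $n=\dim N\ge n_0$, and regard $U$ as a function of $y\in\R^n$ that depends only on the first $n_0$ coordinates. Take normal coordinates on a ball $\Omega\subset N$. The derivatives of $U$ are bounded. So if $\Omega$ is small, we may replace the Euclidean inner product in \eqref{U2} and \eqref{U3} by $g_N$ at any point of $\Omega$, at the price of replacing the constants $1$ and $1-3\eta$ by $0$ and $1-\frac52\eta$.

Put $B'=\frac12\sup|\tr_PU|$. By \eqref{U1}, we can choose $\rho\in C_0^\infty(\Omega)$, with $0\le\rho\le1$ and $L^1$-close to $\mathbf 1_\Omega$, such that
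\begin{equation}\label{rho}
\int_N\big(\rho\overline\phi+B'\rho(1-\rho)\big)<0 .
\end{equation}
Define
\[
u(x,y)=\eps^2\Big(\rho(y)\,U\big(x,\tfrac y\eps\big)+B'\rho(y)(1-\rho(y))\,g_1\Big).
\]
Then $u$ is Codazzi on each fiber $M_1\times\{y\}$. The tensor $u$ and its derivatives along $E_1$ are $O(\eps^2)$, and for unit vectors $\nu,\nu'\in E_2$,
\[
\nabla_\nu u=\eps\rho\,\partial_\nu U+O(\eps^2),\qquad\nabla^2_{\nu,\nu'}u=\rho\,\partial_\nu\partial_{\nu'}U+O(\eps).
\]

Every plane $P\subset E_1$ is tangent to a totally geodesic surface of curvature $-1$. By \eqref{plane}--\eqref{normal} and \eqref{U2},
\begin{align*}
T^+(P)&=\eps^2\Big(\frac\rho2\tr_PU+B'\rho(1-\rho)-\frac{\rho^2}4\sum_\nu\det(\partial_\nu U|_P)\Big)+O(\eps^3)\\
&\ge\eps^2\rho^2\Big(\frac12\tr_PU-\frac14\sum_\nu\det(\partial_\nu U|_P)\Big)-C\eps^3\ \ge\ -C\eps^3,
\end{align*}
while $T^-(P)=2+O(\eps^2)$. For $X,Y\in E_1$ and $\nu,\nu'\in E_2$, we have $A(\nu,\nu',Y)=0$ and $A(X,\nu',Y)=\frac12\nabla_{\nu'}u(X,Y)$. So \eqref{curv} gives
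\[
g(R_g(X,\nu)\nu',Y)=-\frac12\nabla^2_{\nu,\nu'}u(X,Y)+O(\eps^2).
\]
Together with \eqref{U3}, this shows that $T^\pm(\beta,\beta)\ge2\eta|\beta|^2$ for all mixed $\beta=\sum_ie_i\wedge\nu_i$, once $\eps$ is small. Since $d_1u=d_2u=0$ and $|\nabla u|=O(\eps)$, \eqref{cross} allows us to apply Lemma \ref{tilt} with $\gamma_i=O(\eps^2)$. Hence $T^\pm(P)\ge-C\eps^3$ for all tangent planes of $M$.

Finally, the $H_\beta$ are traceless, and $\phi(y/\eps)$ converges weakly to $\overline\phi$. Therefore
\[
\lim_{\eps\to0}\frac{\Vol(M,g)-\Vol(M,g_0)}{\eps^2}=\frac a2\Vol(M_1)\int_N\big(\rho\overline\phi+B'\rho(1-\rho)\big),
\]
which is negative by \eqref{rho}. This proves \eqref{goal}, and with it \eqref{strict}. \qed

\end{document}
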